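\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\ddbar}{\sqrt{-1}\partial\overline{\partial}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\ul}{\underline{u}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{question}{Question}[section]
\numberwithin{equation}{section}

\begin{document}

\title[Failure of $W^{2,1}$ regularity]{Failure of $W^{2,1}$ regularity for the complex Monge-Amp\`ere equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By work of De Philippis-Figalli and Mooney, every convex solution of the real Monge-Amp\`ere equation with density between two positive constants lies in $W^{2,1}_{\rm loc}$. We show that the complex analogue is false in every dimension $n\geq2$, even for density one. There is a solution, H\"older continuous with every exponent less than one, whose Laplacian has a singular part. There is also a bounded solution that is $W^{2,1}$ on no open set. The first example is optimal in the H\"older scale: we prove that the complex Hessian is integrable whenever the solution has modulus of continuity $r|\log r|^{1/2}$.
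\end{abstract}

\maketitle

\section{Introduction}

Let $B$ be the unit ball in $\C^n$, $n\geq 2$, and let $\beta=\ddbar|z|^2$. We consider locally bounded plurisubharmonic (psh) solutions, in the sense of Bedford-Taylor \cite{BT76,BT82}, of
\begin{equation}\label{ma}
(\ddbar u)^n=f\beta^n .
\end{equation}
Throughout the paper $f$ is a positive Lipschitz function on $\overline B$. The main case is $f=1$, in which smooth solutions are potentials of Ricci-flat K\"ahler metrics.

The complex Hessian of a psh function is a matrix of measures, all dominated by the trace measure
$$\mu_u=n\,\ddbar u\wedge\beta^{n-1},$$
a constant multiple of $\Delta u$. The weakest second order regularity one can ask of a solution is that these measures be functions.

For the real equation this always holds. De Philippis-Figalli \cite{DF} proved that strictly convex solutions with density between two positive constants lie in $W^{2,1}_{\rm loc}$, and Mooney \cite{M} removed the assumption of strict convexity. In particular, singular solutions of Pogorelov type are $W^{2,1}$.

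For the complex equation, B\l ocki-Dinew \cite{BD} showed that solutions with $f=1$ are smooth if they lie in $W^{2,p}$ for some $p>n(n-1)$. Singular solutions were found by B\l ocki \cite{B} and He \cite{H}, and Wang-Wang \cite{WW} found one that is not even Dini continuous. All of these examples lie in $W^{2,1}_{\rm loc}$. To our knowledge the following question has remained open.

\begin{question}\label{q}
Does every solution of \eqref{ma} with $f=1$ belong to $W^{2,1}_{\rm loc}$? Is $\mu_u$ at least absolutely continuous?
\end{question}

\subsection{Main results}
The answer to both parts is negative.

\begin{theorem}\label{thm1}
For every $\kappa>2$ there exist a psh solution $u\in C(\overline B)$ of \eqref{ma} and a compact set $E\subset[0,\frac12]$ of length zero, with $0\in E$, such that the following hold.
\begin{enumerate}
\item If $x,y\in\overline B$ and $|x-y|\leq r\leq\frac18$, then
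$$|u(x)-u(y)|\leq Cr|\log r|^\kappa .$$
In particular, $u\in C^{\gamma}(\overline B)$ for every $\gamma<1$.
\item The set $S=\{z\in B: z_1\in E\}$ has zero $(2n-1)$-dimensional Hausdorff measure, and $\mu_u$ gives positive mass to every non-empty relatively open subset of $S$.
\end{enumerate}
Consequently $u$ is not $W^{2,1}$ near any point of $S$. Its real Hessian is not even a measure there.
\end{theorem}

The corresponding a priori estimate for smooth solutions fails as well.

\begin{corollary}\label{cor1}
There are psh functions $u_k\in C^\infty(\overline B)$ with $\det\big((u_k)_{i\bar j}\big)=1$, uniformly bounded in $C^\gamma(\overline B)$ for each $\gamma<1$, such that
$$\|u_k\|_{W^{2,1}(B_{1/2})}\to\infty$$
and the functions $\Delta u_k$ are not uniformly integrable on $B_{1/2}$.
\end{corollary}

We use Pogorelov's device of trapping a solution by a subsolution that is degenerate along a family of discs. Mooney \cite{M} applied it to a Cantor family of segments in the real case, and Dinew-Dinew \cite{DD} used planar fractals to build psh subsolutions with large minimum sets. The additional point here is that a Cantor set $E\subset\C$ can be so small that $1/\operatorname{dist}(\cdot,E)$ is locally integrable, and still carry a measure whose potential is almost Lipschitz. That measure is inherited by the Laplacian of the solution.

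\subsection{Bounded solutions}
Without continuity, the singular part can be spread over the whole ball.

\begin{theorem}\label{thm2}
There is a bounded psh solution $u$ of \eqref{ma} in $B$ such that the singular part of $\mu_u$ gives positive mass to every non-empty open subset of $B$. In particular, $u$ is $W^{2,1}$ on no non-empty open set.
\end{theorem}

Thus no partial regularity theorem holds in the full Bedford-Taylor class, even for $f=1$.

\subsection{Absolute continuity of the complex Hessian}
The solution in Theorem \ref{thm1} cannot be made Lipschitz.

\begin{theorem}\label{thm3}
Let $u$ be a psh solution of \eqref{ma} on an open set $\Omega\subset B$. Suppose that for each compact $K\subset\Omega$ there is $C_K$ with
\begin{equation}\label{mod}
|u(x)-u(y)|\leq C_K\, r|\log r|^{1/2}
\end{equation}
whenever $x,y\in K$ and $|x-y|\leq r\leq\frac18$. Then $\ddbar u$ has coefficients in $L^1_{\rm loc}(\Omega)$.
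\end{theorem}

The proof compares $u$ with its mollifications. Stokes' formula bounds the integral of the trace of one Hessian with respect to the other, and the arithmetic-geometric mean inequality turns this into an $L^1$ bound. The same combination is used by Guo-Song-Sturm \cite[Section 4]{GSS} for two cohomologous K\"ahler metrics on a compact manifold.

For the modulus $r|\log r|^\kappa$, a singular part is therefore impossible when $\kappa\leq\frac12$ and possible when $\kappa>2$. We do not determine the critical power of the logarithm. Theorem \ref{thm3} concerns the complex Hessian only, and makes no claim about the derivatives $u_{ij}$.

\section{Weak solutions of complex Monge-Amp\`ere equations}

We recall the standard facts used below. All psh functions in this section are locally bounded. Let $\rho_r\geq0$ be a smooth radial mollifier supported in the ball of radius $r$, obtained from $\rho_1$ by scaling, and write $u_r=u*\rho_r$.

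\begin{itemize}
\item[(F1)] For every $\varphi\in C(\partial B)$, equation \eqref{ma} has a psh solution $u\in C(\overline B)$ with $u=\varphi$ on $\partial B$ \cite{BT76}. If $f$ and $\varphi$ are smooth, then $u\in C^\infty(\overline B)$ \cite{CKNS}.

\item[(F2)] Let $u,v$ be bounded and psh on a bounded domain. If $(\ddbar v)^n\geq(\ddbar u)^n$ and $\limsup (v-u)\leq0$ at the boundary, then $v\leq u$ \cite{BT82}.

\item[(F3)] The currents $(\ddbar u)^k$ are weakly continuous along decreasing sequences with locally bounded limit \cite{BT82}.

\item[(F4)] We have $\mu_{\max(u,v)}=\mu_v$ on $\{v>u\}$. If $(\ddbar u)^n$ and $(\ddbar v)^n$ are both at least $\beta^n$, so is $(\ddbar\max(u,v))^n$ \cite[Chapter 3]{GZ}.

\item[(F5)] If $(\ddbar u)^n\geq g^n\beta^n$ with $g\geq0$ continuous, then
$$\det\big((u_r)_{i\bar j}\big)^{1/n}\geq g*\rho_r .$$
See \cite[Section 5]{BT76} and \cite[Section 1]{EGZ}.
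\end{itemize}

By Minkowski's determinant inequality and (F3), the hypothesis of (F5) also gives
\begin{equation}\label{mink}
\big(\ddbar(u+a|z|^2)\big)^n\geq(g+a)^n\beta^n\qquad(a\geq0).
\end{equation}

The next lemma is a classical inequality of potential theory, associated with de la Vall\'ee Poussin and Grishin.

\begin{lemma}\label{contact}
If $v\leq u$ are psh, then $\mu_u\geq\mu_v$ on $\{u=v\}$.
\end{lemma}

\begin{proof}
Let $Z\subset\{u=v\}$ be compact. The functions $\max(u,v+\epsilon)$ converge uniformly to $u$ as $\epsilon\to0^+$, and $Z\subset\{v+\epsilon>u\}$. Weak convergence and (F4) give
$$\mu_u(Z)\geq\limsup_{\epsilon\to0}\mu_{\max(u,v+\epsilon)}(Z)=\mu_v(Z).$$
The lemma follows by inner regularity.
\end{proof}

\section{A Cantor set and its potential}

Fix $\kappa>2$ and put
$$b=\kappa-1>1,\qquad \ell_k=2^{-k-1}(k+1)^{-b}\quad(k\geq0).$$
Then $2^{-1-b}\ell_k\leq\ell_{k+1}<\ell_k/2$. Let $E_0=[0,\frac12]$. Obtain $E_{k+1}$ from $E_k$ by replacing each interval with its two end subintervals of length $\ell_{k+1}$. Thus $E_k$ consists of $2^k$ disjoint closed intervals of length $\ell_k$, and
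\begin{equation}\label{bc}
\sum_{k\geq0}2^k\ell_k<\infty .
\end{equation}
This is a condition of Beurling-Carleson type. The set $E=\bigcap_kE_k$ has length zero and contains $0$.

Let $\nu$ be the probability measure on $E$ that gives mass $2^{-k}$ to each interval of $E_k$. Write $D(z,r)$ for open discs in $\C$, $dA$ for area measure, and $d(z)=\operatorname{dist}(z,E)$. Define
$$m=\nu+\mathbf 1_{D(0,4)\setminus E}\,\frac{dA}{d}.$$

\begin{lemma}\label{growth}
For $z\in\C$ and $0<r\leq\frac12$ we have $m(D(z,r))\leq Cr|\log r|^b$.
\end{lemma}

\begin{proof}
Choose $k$ with $\ell_{k+1}<r\leq\ell_k$. The disc $D(z,2\ell_k)$ meets at most $6$ intervals of $E_k$. Hence $\nu(D(z,r))\leq6\cdot2^{-k}$.

The part of $D(z,r)$ where $d>\ell_k$ contributes at most $\pi\ell_k$ to $\int dA/d$. For $j\geq k$, the part where $\ell_{j+1}<d\leq\ell_j$ is covered by the closed $\ell_j$-neighborhoods of at most $6\cdot2^{j-k}$ intervals of $E_j$. Each neighborhood has area at most $6\ell_j^2$, so this part contributes at most
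$$36\cdot2^{j-k}\,\frac{\ell_j^2}{\ell_{j+1}}\leq C\,2^{-k}\,2^j\ell_j .$$
By \eqref{bc}, $m(D(z,r))\leq C2^{-k}$. Finally $2^{-k}=2\ell_k(k+1)^b\leq Cr|\log r|^b$, because $\ell_k\leq 2^{1+b}r$ and $r\leq2^{-k-1}$.
\end{proof}

In particular $m$ is finite. Its logarithmic potential is
$$p(z)=\int_\C\log|z-\zeta|\,dm(\zeta),\qquad p_{z\bar z}=\frac\pi2\,m .$$

\begin{lemma}\label{pot}
The function $p$ is finite, and $|p(z)-p(z')|\leq Cr|\log r|^\kappa$ whenever $|z-z'|\leq r\leq\frac18$.
\end{lemma}

\begin{proof}
For every $a\in\C$, Lemma \ref{growth} gives
$$\int_{D(a,3r)}\log\frac{3r}{|a-\zeta|}\,dm(\zeta)=\int_0^{3r}m(D(a,s))\,\frac{ds}s\leq Cr|\log r|^b .$$
So $p$ is finite. For $\zeta\in D(z,2r)$ we have
$$\big|\log|z-\zeta|-\log|z'-\zeta|\big|\leq\log\frac{3r}{|z-\zeta|}+\log\frac{3r}{|z'-\zeta|},$$
and these $\zeta$ contribute at most $Cr|\log r|^b$ to $|p(z)-p(z')|$. For the other $\zeta$ the left side is at most $2r/|z-\zeta|$. They contribute at most
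$$2r\int_{2r}^\infty m(D(z,s))\,\frac{ds}{s^2}\leq Cr|\log r|^{b+1}. \qedhere$$
\end{proof}

\section{A subsolution with a singular part}

Let $w$ be the regularized distance to $E$ \cite[Chapter VI, Theorem 2]{S}. It is smooth on $\C\setminus E$ and satisfies there
\begin{equation}\label{whit}
C^{-1}d\leq w\leq Cd,\qquad|\nabla w|\leq C,\qquad|\nabla^2w|\leq C/d .
\end{equation}
Extended by zero on $E$, it is Lipschitz on $\C$.

\begin{lemma}\label{w21}
We have $w\in W^{2,1}(D(0,4))$.
\end{lemma}

\begin{proof}
The pointwise Hessian of $w$ is integrable by \eqref{whit} and Lemma \ref{growth}. It remains to identify it with the distributional Hessian. The Lipschitz functions
$$\chi_j=\min\{1,(d/\ell_j-1)_+\}$$
vanish near $E$ and tend to $1$ off $E$. The set $\{d\leq2\ell_j\}$ has area at most $20\cdot2^j\ell_j^2$, so
$$\int|\nabla\chi_j|\,dA\leq20\cdot2^j\ell_j\to0 .$$
Since $\nabla w$ is bounded, we may pass to the limit in $L^1(D(0,4))$ in the identity
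$$\nabla(\chi_j\nabla w)=\chi_j\nabla^2w+\nabla\chi_j\otimes\nabla w. \qedhere$$
\end{proof}

Write $z=(z_1,z_2,z'')$, where $z''\in\C^{n-2}$ is absent if $n=2$. On $\{|z_1|<4,\ |z_2|<2\}$ define
\begin{equation}\label{defv}
v(z_1,z_2)=Ap(z_1)+w(z_1)|z_2|^2,\qquad V(z)=v(z_1,z_2)+|z''|^2 .
\end{equation}
Let $\mathcal L$ denote Lebesgue measure in the variables $(z_2,z'')$.

\begin{lemma}\label{sub}
If the constant $A$ is large, then $v$ and $V$ are continuous and psh, and
\begin{enumerate}
\item $(\ddbar V)^n\geq\beta^n$;
\item $V$ is independent of $z_2$ when $z_1\in E$;
\item $\mu_V=c\,\nu\otimes\mathcal L$ on $\{z_1\in E\}$, for some $c>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
On $D(0,4)\setminus E$ the function $1/d$ is locally Lipschitz, so $p$ is $C^2$ there. For $z_1\notin E$, \eqref{whit} gives
$$v_{1\bar1}\geq\frac{A-C}{d},\qquad v_{2\bar2}=w\geq\frac dC,\qquad|v_{1\bar2}|\leq C,$$
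with $C$ independent of $A$. For large $A$, the pointwise complex Hessian of $V$ is therefore positive definite off $\{z_1\in E\}$, with determinant at least $1$.

By Lemma \ref{w21}, the distributional complex Hessian of $V$ is the sum of this locally integrable matrix and the positive measure $\frac{\pi A}2\,\nu\otimes\mathcal L$ in the $(1,\bar1)$ entry. As $V$ is continuous, it is psh, and so is $v$. This also proves (3). Inequality (1) holds on the open set $\{z_1\notin E\}$, whose complement is a null set for $\beta^n$, so it holds everywhere. Finally, (2) holds because $w=0$ on $E$.
\end{proof}

From now on $A$ is fixed, and $M=(\max_{\overline B}f)^{1/n}$.

\section{Proof of Theorem \ref{thm1}}

Put $\ul=MV$. By (F1), there is a psh solution $u\in C(\overline B)$ of \eqref{ma} with $u=\ul$ on $\partial B$.

\begin{lemma}\label{trap}
On $\overline B$ we have
\begin{equation}\label{trapeq}
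0\leq u-\ul\leq Mw(z_1)(1-|z|^2).
\end{equation}
\end{lemma}

\begin{proof}
The first inequality follows from Lemma \ref{sub}(1) and (F2). The function
$$\ul+Mw(z_1)(1-|z|^2)=M\big(Ap(z_1)+w(z_1)(1-|z_1|^2-|z''|^2)+|z''|^2\big)$$
does not depend on $z_2$ and equals $u$ on $\partial B$. Fixing $z_1$ and $z''$ cuts out a disc in $B$ on which $u$ is subharmonic. The maximum principle on these discs gives the second inequality.
\end{proof}

\begin{lemma}\label{modu}
If $x,y\in\overline B$ and $|x-y|\leq r\leq\frac18$, then $|u(x)-u(y)|\leq Cr|\log r|^\kappa$.
\end{lemma}

\begin{proof}
Write $\sigma=r|\log r|^\kappa\geq r$. The estimate holds for $\ul$, by Lemma \ref{pot} and because $w$ is Lipschitz. Let $|h|\leq r$ and $B_h=B\cap(B-h)$. If $z\in\partial B_h$, then $z$ or $z+h$ lies on $\partial B$, so $1-|z+h|^2\leq2r$. By \eqref{trapeq},
$$u(z+h)\leq\ul(z+h)+Cr\leq\ul(z)+C_1\sigma\leq u(z)+C_1\sigma .$$
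Let $L$ be the Lipschitz constant of $g=f^{1/n}$, and set
$$\tilde u(z)=u(z+h)+Lr(|z|^2-1)-C_1\sigma .$$
Then $\tilde u\leq u$ on $\partial B_h$. By \eqref{mink},
$$(\ddbar\tilde u)^n\geq\big(g(z+h)+Lr\big)^n\beta^n\geq f\beta^n$$
on $B_h$. Hence $\tilde u\leq u$ by (F2), and so $u(z+h)-u(z)\leq(C_1+L)\sigma$. Replacing $h$ by $-h$ completes the proof.
\end{proof}

Lemma \ref{modu} is part (1) of Theorem \ref{thm1}. By \eqref{trapeq} we have $u\geq\ul$, with equality on $S$. Lemmas \ref{contact} and \ref{sub}(3) give
$$\mu_u\geq Mc\,\nu\otimes\mathcal L\quad\text{on }S .$$
Since $\nu$ has support $E$, every non-empty relatively open subset of $S$ has positive mass. The set $S$ is covered by $C2^k\ell_k^{2-2n}$ cubes of side $\ell_k$, and $2^k\ell_k\to0$. Hence $\mathcal H^{2n-1}(S)=0$, which proves (2).

Suppose that the real Hessian of $u$ were a measure near a point of $S$. Since $u$ is subharmonic, $\nabla u\in L^1_{\rm loc}$, so $\nabla u$ would be locally of bounded variation there. The derivative of a BV function on $\mathbb R^{2n}$ does not charge $\mathcal H^{2n-1}$-null sets \cite[Lemma 3.76]{AFP}. This contradicts (2), and Theorem \ref{thm1} is proved.

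\begin{proof}[Proof of Corollary \ref{cor1}]
Take $f=1$, so that $M=1$. Let $p_k$ and $w_k$ be mollifications of $p$ and $w$ in $\C$ at scale $1/k$, and put
$$V^{(k)}=Ap_k(z_1)+w_k(z_1)|z_2|^2+|z''|^2 .$$
This function is smooth near $\overline B$. Its complex Hessian dominates an average of positive matrices of determinant at least $1$. By concavity of $\det^{1/n}$, it is positive with determinant at least $1$.

Let $u_k\in C^\infty(\overline B)$ solve \eqref{ma} with boundary values $V^{(k)}$. The proofs of Lemmas \ref{trap} and \ref{modu} apply with $p_k,w_k$ in place of $p,w$, and with constants independent of $k$. This gives the uniform H\"older bounds. By (F2), $u_k\to u$ uniformly.

If a subsequence were bounded in $W^{2,1}(B_{1/2})$, the real Hessian of $u$ would be a measure on $B_{1/2}$. If the $\Delta u_k$ were uniformly integrable on $B_{1/2}$, then $\mu_u$ would be absolutely continuous there. Since $0\in S$, both are impossible.
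\end{proof}

\section{Proof of Theorem \ref{thm2}}

We insert copies of the function $v$ from \eqref{defv} along a dense family of thin tubes. Let $Q=\{|z_1|<2,\ |z_2|<\frac32\}\subset\C^2$. Let $D_1,D_2,\dots$ be the open discs with rational center and radius contained in $D(0,1)$.

\begin{lemma}\label{induct}
Put $v_0=v$. For $j\geq1$ there are functions $v_j\in C(\overline Q)$, psh in $Q$, and sets
$$F_j=a_j+\big(E\cap[0,\ell_{k_j}]\big)\subset D_j,$$
with the following properties.
\begin{enumerate}
\item $v_j\leq v_{j-1}$ and $\inf v_j\geq\inf v_{j-1}-2^{-j}$.
\item $V_j=v_j+|z''|^2$ satisfies $(\ddbar V_j)^n\geq\beta^n$.
\item For $z_1$ near $F_j$, $v_j(z_1,z_2)-v(z_1-a_j,z_2)$ is constant.
\item For $z_1$ near $F_1\cup\dots\cup F_{j-1}$, $v_j-v_{j-1}$ is a harmonic function of $z_1$ alone.
\end{enumerate}
\end{lemma}

\begin{proof}
Property (2) holds for $j=0$ by Lemma \ref{sub}. Suppose that $v_{j-1}$ has been constructed, and set $t=\inf v_{j-1}$ and $\eta=2^{-j-2}$. The compact set $F_1\cup\dots\cup F_{j-1}$ has area zero, so we can choose $a=a_j\in D_j$ outside it. Since $0\in E$, the function $v(0,\cdot)$ is constant. Choose the constant $c'$ so that
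$$\tilde v(z_1,z_2)=v(z_1-a,z_2)+c'$$
equals $t-2\eta$ on $\{z_1=a\}$.

Take $\delta>0$ so small that $\overline{D(a,\delta)}$ lies in $D_j$ and misses $F_1\cup\dots\cup F_{j-1}$, and that
$$t-3\eta\leq\tilde v\leq t-\eta\quad\text{on }\overline Q\cap\{|z_1-a|\leq\delta\}.$$
Then take $\epsilon>0$ with $\epsilon\log(3/\delta)<\eta$, and put
$$v'=v_{j-1}+\epsilon\log\frac{|z_1-a|}{3}.$$
We have $v'\leq v_{j-1}$ on $\overline Q$, and $v'>t-\eta$ where $|z_1-a|\geq\delta$. Define
$$v_j=\begin{cases}\max(v',\tilde v),&|z_1-a|\leq\delta,\\ v',&|z_1-a|\geq\delta.\end{cases}$$

Near $\{|z_1-a|=\delta\}$ we have $v_j=v'$, and for $z_1$ near $a$ we have $v_j=\tilde v$. So $v_j$ is continuous and psh. It satisfies $t-3\eta\leq v_j\leq v_{j-1}$, which gives (1). Off $\{z_1=a\}$ the logarithm is pluriharmonic, so (2) follows from the induction hypothesis, Lemma \ref{sub}(1) and (F4). Property (3) holds if $k_j$ is large, and (4) holds by the choice of $\delta$.
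\end{proof}

By (1), the functions $MV_j$ decrease to a psh function $\ul$ that is bounded near $\overline B$. By (2) and (F3), $(\ddbar\ul)^n\geq f\beta^n$ in $B$. Put $S_j=\{z\in B:z_1\in F_j\}$. By (3) and (4), $\ul$ is independent of $z_2$ when $z_1\in F_j$.

Let $\nu_j\neq0$ be the translate by $a_j$ of $\nu|_{[0,\ell_{k_j}]}$. For $i\geq j$, properties (3) and (4) and Lemma \ref{sub}(3) give $\mu_{V_i}=c\,\nu_j\otimes\mathcal L$ on $S_j$. The mass of a compact set is upper semicontinuous under weak convergence. Hence
\begin{equation}\label{massj}
\mu_{\ul}\geq Mc\,\nu_j\otimes\mathcal L\quad\text{on }S_j .
\end{equation}

Choose $\varphi_k\in C(\partial B)$ decreasing to the upper semicontinuous function $\ul|_{\partial B}$. Let $u_k$ solve \eqref{ma} with boundary values $\varphi_k$. By (F2), $\ul\leq u_{k+1}\leq u_k$. By (F3), $u=\lim u_k$ is a bounded psh solution of \eqref{ma}, and $u\geq\ul$.

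Fix $z_1\in F_j$ and $z''$, and consider the corresponding disc in $B$. On its closure $\ul$ is constant. On the disc, $u_k$ is at most the Poisson integral of $\varphi_k$ over the boundary circle. These integrals decrease to the same constant, by monotone convergence. Hence $u=\ul$ on $S_j$. Lemma \ref{contact} and \eqref{massj} now give
$$\mu_u\geq Mc\,\nu_j\otimes\mathcal L\quad\text{on }S_j .$$

Every non-empty open subset of $B$ contains $D_j\times O$ for some $j$ and some non-empty open $O\subset\C^{n-1}$. The Lebesgue null set $F_j\times O$ has positive $\mu_u$-mass. This proves Theorem \ref{thm2}.

\section{Proof of Theorem \ref{thm3}}

It suffices to show that $\mu_u$ is absolutely continuous. If it is not, there is a compact Lebesgue null set $Z\subset\Omega$ with
$$m_0=\mu_u(Z)>0 .$$
Fix an open set $W$ with $Z\subset W\Subset\Omega$, and $\chi\in C_c^\infty(\Omega)$ with $0\leq\chi\leq1$ and $\chi=1$ on $W$. Integrals of functions and volumes are taken with respect to $\beta^n$. We write
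$$\sigma(r)=r|\log r|^{1/2}.$$
The number $r>0$ is always small, and constants do not depend on it.

Let $H_r$ be the complex Hessian of $u_r=u*\rho_r$. By Lebesgue's differentiation theorem for measures, $H_r$ converges almost everywhere as $r\to0$ to the density $H\in L^1_{\rm loc}$ of the absolutely continuous part of the complex Hessian of $u$. Put
$$\tau=\tr H,\qquad\tau_r=\tr H_r,\qquad g=f^{1/n}.$$
By (F5), on the support of $\chi$,
\begin{equation}\label{dets}
(\det H_r)^{1/n}\geq g-Cr,\qquad\det H\geq f\quad\text{a.e.}
\end{equation}
The second derivatives of $\rho_r$ have integral zero and $L^1$ norm $O(r^{-2})$. So \eqref{mod} gives
\begin{equation}\label{taur}
\tau_r\leq C\,\frac{\sigma(r)}{r^2}\quad\text{on }W .
\end{equation}

\begin{lemma}\label{ratio}
Let $G_r=\{x\in W:\tau_r\geq2n\tau\}$. Then
$$\int_{G_r}\frac{\tau_r}{\tau}\leq C_0\,\sigma(r).$$
\end{lemma}

\begin{proof}
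Put $P_r=\frac1n\det H\cdot\tr(H^{-1}H_r)$. For small $\epsilon>0$,
$$\ddbar u_r\wedge(\ddbar u_\epsilon)^{n-1}=\tfrac1n\det H_\epsilon\cdot\tr(H_\epsilon^{-1}H_r)\,\beta^n .$$
As $\epsilon\to0$, $u_\epsilon$ decreases to $u$. By (F3) and Fatou's lemma,
$$\int\chi P_r\leq\int\chi\,\ddbar u_r\wedge(\ddbar u)^{n-1}.$$
Subtract $\int\chi f=\int\chi(\ddbar u)^n$ and integrate by parts. This gives
\begin{equation}\label{stokes}
\int\chi(P_r-f)\leq\int(u_r-u)\,\ddbar\chi\wedge(\ddbar u)^{n-1}\leq C\sigma(r),
\end{equation}
by \eqref{mod} and because $(\ddbar u)^{n-1}$ has locally finite mass.

The arithmetic-geometric mean inequality and \eqref{dets} give
$$P_r\geq(\det H)^{\frac{n-1}n}(\det H_r)^{\frac1n}\geq f-Cr$$
almost everywhere on the support of $\chi$. Since $r\leq\sigma(r)$, \eqref{stokes} improves to
$$\int_W(P_r-f)_+\leq C\sigma(r).$$
Finally $H\leq\tau I$, so $P_r\geq f\tau_r/(n\tau)$. On $G_r$ this gives $P_r-f\geq f\tau_r/(2n\tau)$. The lemma follows because $f$ has a positive lower bound.
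\end{proof}

\begin{lemma}\label{level}
Let $\lambda(r)=m_0/(4C_0\sigma(r))$. There is $c>0$ such that, for all small $r$,
$$\Vol\{x\in W:\tau\geq\lambda(r)\}\geq c\,\frac{r^2}{\sigma(r)} .$$
\end{lemma}

\begin{proof}
Let $Z_r\subset W$ be the closed $r$-neighborhood of $Z$. The measure $\tau_r\beta^n$ is the mollification of $\mu_u$, so $\int_{Z_r}\tau_r\geq m_0$. Since $\Vol(Z_r)\to0$ and $\tau\in L^1(W)$, for small $r$ we have
$$\int_{Z_r\setminus G_r}\tau_r\leq2n\int_{Z_r}\tau\leq\frac{m_0}4 .$$
By Lemma \ref{ratio},
$$\int_{G_r\cap\{\tau<\lambda(r)\}}\tau_r\leq\lambda(r)\,C_0\,\sigma(r)=\frac{m_0}4 .$$
Therefore
$$\int_{Z_r\cap\{\tau\geq\lambda(r)\}}\tau_r\geq\frac{m_0}2,$$
and the lemma follows from \eqref{taur}.
\end{proof}

Take $r_k=4^{-k}$ and $\lambda_k=\lambda(r_k)$. Then $\lambda_k\geq2\lambda_{k-1}$ for $k\geq2$. For $k_0$ large, Lemma \ref{level} gives
\begin{align*}
\int_W\tau&\geq\sum_{k\geq k_0}(\lambda_k-\lambda_{k-1})\Vol\{x\in W:\tau\geq\lambda_k\}\\
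&\geq c'\sum_{k\geq k_0}\frac{r_k^2}{\sigma(r_k)^2}=c'\sum_{k\geq k_0}\frac1{k\log4}=\infty
\end{align*}
with $c'>0$. This contradicts $\tau\in L^1(W)$ and proves Theorem \ref{thm3}.

\end{document}
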